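\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[vmargin=1in, hmargin=1.25in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{step}{Step}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\Or}{Or}
\DeclareMathOperator{\Prim}{Prim}
\DeclareMathOperator{\Cot}{Cotor}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
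\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\kk}{\Bbbk}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\oH}{\overline{\HH}}
\newcommand{\oA}{\overline{A}}
\newcommand{\Byk}{Bykovski\u{\i}}
\newcommand{\p}[1]{\medskip\noindent{\bf #1.}}

\title{Parabolic restriction and the integral top cohomology of congruence subgroups of $\SL_n(\Z)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
The Lee--Szczarba map restricts the top cohomology of the principal congruence subgroup $\Gamma_n(p)$ to Borel subgroups. Miller--Patzt--Putman proved that it is injective only for $p\le 5$. We show that when all proper parabolic subgroups are used, restriction is an isomorphism on integral cohomology modulo torsion, for every level $N\ge 3$ and every $n\ge 5$. At odd prime level, we prove that the torsion is generated in ranks at most $8$, so its exponent is bounded independently of $n$. We also prove that the kernel of the Lee--Szczarba map is generated by the first homology of the modular curve, and we find an obstruction to integral surjectivity when $n=4$.
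\end{abstract}

\tableofcontents

\section{Introduction}

For $N\ge3$, the kernel $\Gamma_n(N)$ of $\SL_n(\Z)\to\SL_n(\Z/N)$ is a torsion-free group of cohomological dimension $\nu=\binom n2$. This paper is about its top cohomology group $\HH^\nu(\Gamma_n(N))$, and about how far that group is determined by the same groups for smaller $n$. Coefficients are in $\Z$ unless we say otherwise.

\p{Steinberg coinvariants}
Let $\cT_n(\Q)$ be the Tits building of $\SL_n(\Q)$ and let $\St_n(\Q)=\widetilde{\HH}_{n-2}(\cT_n(\Q))$. Borel--Serre duality \cite{BS} gives
\[\HH^\nu(\Gamma_n(N))\cong \St_n(\Q)_{\Gamma_n(N)}.\]
For $n=2$, this is the first homology of the compact modular curve $\cX(N)$ relative to its cusps. For $m\le n$, appending the standard basis vectors $e_{m+1},\ldots,e_n$ to an apartment defines a map
\[\iota\colon \HH^{\binom m2}(\Gamma_m(N))\longrightarrow \HH^{\binom n2}(\Gamma_n(N)).\]

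\p{The Lee--Szczarba map}
For a prime $p$, Lee--Szczarba \cite{LS} conjectured that the natural map
\begin{equation}\label{eqn:ls}
\St_n(\Q)_{\Gamma_n(p)}\longrightarrow \widetilde{\HH}_{n-2}(\cT_n(\Q)/\Gamma_n(p))
\end{equation}
is an isomorphism. Miller--Patzt--Putman \cite[Theorem A]{MPP} showed that it is onto for all $p$ and injective exactly for $p\le5$. For larger $p$ they gave a lower bound on the rank of its kernel.

\p{Later work}
Pal \cite{Pal} extended surjectivity to Euclidean number rings, and proved injectivity when the units have index at most $2$ in the multiplicative group of the residue field. With complex coefficients, Schwermer \cite{Sch} showed that only cusp forms on Levi subgroups with blocks of size at most $3$ can contribute in degree $\nu$, and he constructed Eisenstein classes from them. Scalamandre \cite{Sca} found the multiplicity of the finite Steinberg representation. None of these results describes the integral group when $p\ge7$.

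\p{Using all parabolic subgroups}
Write $\Gamma=\Gamma_n(N)$. For a parabolic $\Q$-subgroup $P$, the group $\Gamma_P=\Gamma\cap P$ also has cohomological dimension $\nu$. If $P$ is a Borel subgroup, then $\HH^\nu(\Gamma_P)\cong\Z$, and \eqref{eqn:ls} records the restrictions of a class to these subgroups. We replace it by
\[r_n\colon \HH^\nu(\Gamma)\longrightarrow\varprojlim_P \HH^\nu(\Gamma_P).\]
The target consists of the families of classes, one for each proper parabolic $P$, that are compatible with restriction and with conjugation by $\Gamma$. Each $\HH^\nu(\Gamma_P)$ is a tensor product of top cohomology groups of smaller rank. Write $\oH$ for cohomology modulo torsion. Our main theorem is the following.

\begin{maintheorem}\label{theorem:main}
For all $N\ge3$ and $n\ge5$, restriction is an isomorphism
\[\overline r_n\colon\oH{}^\nu(\Gamma_n(N))\xrightarrow{\ \cong\ }\varprojlim_P\oH{}^\nu(\Gamma_n(N)\cap P).\]
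For $n=4$, it is injective with finite cokernel.
\end{maintheorem}

No primes are inverted here. Thus for $n\ge5$ a compatible family extends with no denominator, and the lattices for $n\le4$, together with their restriction maps, determine all the others.

\p{Torsion}
Computations for $\GL_3$ \cite{AGMY} indicate that the top cohomology of a congruence subgroup can have a great deal of torsion. At prime level, we show that all torsion comes from bounded rank.

\begin{maintheorem}\label{theorem:torsion}
Let $p$ be an odd prime.
\begin{enumerate}
\item For $n\ge8$, the torsion of $\HH^{\binom n2}(\Gamma_n(p))$ is generated as an $\SL_n(\F_p)$-module by the image under $\iota$ of the torsion of $\HH^{28}(\Gamma_8(p))$.
\item The exponent $e(p)$ of this torsion is the same for all $n\ge8$. It annihilates the kernel and cokernel of $r_n$ for all $n\ge5$.
\item Let $\ell$ be any prime. If the analogue of $r_n$ with coefficients in $\F_\ell$ is injective for $5\le n\le8$, then it is bijective for all $n\ge6$.
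\end{enumerate}
\end{maintheorem}

\p{The kernel of the Lee--Szczarba map}
We also identify the kernel in the theorem of Miller--Patzt--Putman.

\begin{maintheorem}\label{theorem:kernel}
For an odd prime $p$ and $n\ge2$, the kernel of \eqref{eqn:ls} is generated as an $\SL_n(\F_p)$-module by $\iota(\HH_1(\cX(p)))$.
\end{maintheorem}

Their injectivity theorem for $p=3$ and $p=5$ is the case where $\cX(p)$ is a sphere.

\p{Rank four}
Compatible integral families do not always extend. The obstruction below comes from the third homology of $\SL_4(\F_p)$, and reflects the fact that $K_3(\F_p)\cong\Z/(p^2-1)$.

\begin{maintheorem}\label{theorem:four}
Let $p$ be a prime and let $\ell\ge5$ be a prime dividing $p^2-1$. Then at level $p$ the cokernel of $r_4$ has order divisible by $\ell$. The same holds for $\overline r_4$ if $\HH^3(\Gamma_3(p))$ has no $\ell$-torsion.
\end{maintheorem}

\p{What remains open}
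We do not know whether $r_n$ itself is an isomorphism for $n\ge5$. Its injectivity is closely related to the conjectured vanishing of non-Eisenstein torsion classes outside the tempered range \cite{CG}. For given $p$ and $\ell$, Theorem \ref{theorem:torsion} reduces injectivity with $\F_\ell$-coefficients to four values of $n$. We do not claim that the number $8$ is optimal.

\p{Outline}
Our proofs combine a product and a coproduct on Steinberg modules. The product was studied by Miller--Nagpal--Patzt \cite{MNP}, and the resulting Hopf algebras by Ash--Miller--Patzt \cite{AMP} and Brown--Chan--Galatius--Payne \cite{BCGP}. Miller--Pal--Patzt \cite{MPaP}, following Kupers--Rudenko--Sierra, express the compatibility using two monoidal structures and deduce lower bounds for congruence subgroups. Kontsevich--Pestun--Tschinkel \cite{KPT} had earlier introduced such operations for groups of type $\Gamma_1(N)$, and conjectured that there are no rational primitives above rank $3$.

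The main new tool is a structure theorem for two-sided Hopf modules, proved in \S\ref{section:hopf}. In \S\ref{section:restriction} we combine it with the classification of the discrete spectrum of $\GL_n$ to prove Theorem \ref{theorem:main}, and we then prove Theorem \ref{theorem:four}. Theorems \ref{theorem:torsion} and \ref{theorem:kernel} are proved in \S\ref{section:prime}.

\section{Hopf modules over \texorpdfstring{$\Z/N$}{Z/N}}\label{section:hopf}

Fix $R=\Z/N$ and a coefficient ring $\kk$ that is either $\Z$ or a field. We define our objects in \S\ref{section:symbols}, and study one-sided and two-sided Hopf modules in \S\ref{section:onesided} and \S\ref{section:twosided}.

\subsection{Symbols}\label{section:symbols}

A {\em space} is a finitely generated free $R$-module, and a {\em subspace} is a free direct summand. Let $\SL^\pm(V)$ be the group of automorphisms of $V$ of determinant $\pm1$. An {\em orientation} of $V$ is a generator of its top exterior power, taken up to sign. The set $\Or(V)$ of orientations is a torsor for $O=R^\times/\{\pm1\}$.

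\begin{definition}
A {\em system} $M$ is a functor from spaces and isomorphisms to $\kk$-modules. An element $y\in M(V)$ has {\em degree} $|y|=\operatorname{rank}V$. We write $M_e$ and $M_+$ for the parts of degree $e$ and of positive degree. We use the associative product
\[(M\ast M')(V)=\bigoplus_{W\subset V}M(W)\otimes M'(V/W).\]
\end{definition}

\begin{definition}
A {\em module} is a system $M$ with natural maps $M(H)\to M(V)$, written $y\mapsto v\cdot y$, for all decompositions $V=Rv\oplus H$. We require that $(-v)\cdot y=v\cdot y$ and $u\cdot v\cdot y=-v\cdot u\cdot y$.
\end{definition}

A system concentrated in one degree is a module with zero action. If $M$ and $M'$ are modules, then so is $M\ast M'$, by the rule
\[v\cdot(a\otimes b)=(v\cdot a)\otimes b+(-1)^{|a|}a\otimes(v\cdot b).\]
For a module $M$, let $Q_1(M)(V)$ and $Q_0(M)(V)$ be the homology at the middle and right terms of
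\begin{equation}\label{eqn:q}
\bigoplus_{V=Ru\oplus Rv\oplus W}M(W)\longrightarrow\bigoplus_{V=Rv\oplus H}M(H)\longrightarrow M(V).
\end{equation}
Here we write $v|y$ for $y$ in the summand indexed by $(\pm v,H)$, and the maps are $y\mapsto u|(v\cdot y)+v|(u\cdot y)$ and $v|y\mapsto v\cdot y$. Thus $M$ is generated in degrees $\le d$ if and only if $Q_0(M)$ vanishes above degree $d$. A short exact sequence of modules gives a six-term exact sequence in $Q_1$ and $Q_0$.

Let $\Lambda(V)$ be generated by {\em symbols} $[v_1,\ldots,v_n]$, one for each ordered basis of $V$, that are antisymmetric and do not depend on the signs of the $v_i$. It is graded by $\Or(V)$. Symbols on complementary subspaces multiply by concatenation, and $\Lambda$ is the free module on the empty symbol $1$. The module map $\Delta\colon\Lambda\to\Lambda\ast\Lambda$ with $\Delta(1)=1\otimes1$ is the coassociative coproduct
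\[\Delta[v_1,\ldots,v_n]=\sum_{S\subset\{1,\ldots,n\}}\pm[v_i:i\in S]\otimes[v_i:i\notin S],\]
with shuffle signs. An element $z$ of positive degree is {\em primitive} if $\Delta z=z\otimes1+1\otimes z$. The elements
\begin{equation}\label{eqn:byk}
[u,v]-[u,u+v]-[u+v,v]
\end{equation}
are primitive, so $\Delta$ descends to the quotient $A$ of $\Lambda$ by the submodule they generate. The three symbols in \eqref{eqn:byk} lie in one $\SL_2$-orbit, so
\begin{equation}\label{eqn:coinv}
A(V)_{\SL(V)}=0\qquad\text{if }\operatorname{rank}V\ge2.
\end{equation}

\begin{definition}
A {\em symbol coalgebra} is a quotient module $B$ of $\Lambda$ such that:
\begin{itemize}
\item $\Delta$ and the grading by orientations descend to $B$;
\item each $B(V)$ is free over $\kk$, and $B=\Lambda$ in degrees $\le1$;
\item either $B$ is a quotient of $A$, or $2$ is invertible in $\kk$.
\end{itemize}
We write $\Prim(B)$ for its system of primitives.
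\end{definition}

\subsection{One-sided Hopf modules}\label{section:onesided}

Fix a symbol coalgebra $B$. A {\em right Hopf module} is a module $M$ with a coassociative and counital coaction $M\to M\ast B$ that is a module map. An element $y$ is {\em coinvariant} if its coaction is $y\otimes1$. The following is a version of the fundamental theorem of Hopf modules.

\begin{lemma}\label{lemma:hopf}
A right Hopf module has a filtration $M=M^0\supset M^1\supset\cdots$ in which $M^j$ vanishes below degree $j$ and $M^j/M^{j+1}\cong M^j_j\ast B$. Moreover, $M$ is generated as a module by its coinvariant elements.
\end{lemma}
\begin{proof}
Given $M^j$, the projection $M^j\to M^j_j$ is a module map. The coaction therefore gives a map of Hopf modules $M^j\to M^j_j\ast B$ that is the identity in degree $j$. The target is generated in degree $j$, since $v_1\cdots v_m\cdot(x\otimes1)=\pm x\otimes[v_1,\ldots,v_m]$. So the map is onto, and we let $M^{j+1}$ be its kernel. The $M^j_j$ generate $M$, and they are coinvariant for degree reasons.
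\end{proof}

For a right Hopf module $M$, let $\cK^e(M)(V)$ be the sum of the $M(W)$ over the subspaces $W\subset V$ of corank $e$. Define $\partial\colon\cK^e\to\cK^{e+1}$ by applying $M\to M\ast B_1$ and then sending each $[v]\in B_1$ to $1$. On symbols,
\[\partial[v_1,\ldots,v_j]=\sum_{i}(-1)^{j-i}[v_1,\ldots,\widehat{v_i},\ldots,v_j].\]
Since $\partial^2=0$ on $B_2$, coassociativity gives $\partial^2=0$ for every $M$.

\begin{lemma}\label{lemma:koszul}
For every right Hopf module $M$, the complex $\cK(M)(V)$ is exact at $\cK^e$ for $e\ge1$.
\end{lemma}
\begin{proof}
Let $n=\operatorname{rank}V$. For $M=\Lambda$, we have the augmented chains on the complex of partial bases of $V$ with vectors taken up to sign. Choosing signs and a total order of the vectors makes this complex a retract of the poset of unimodular sequences in $V$. That poset is $(n-2)$-connected, since $R$ has stable rank $1$ \cite[Theorem 2.6]{vdK}. So the lemma holds for $\Lambda$.

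We treat $M=B$ by induction on $n$. In smaller ranks $\cK(B)$ is a bounded complex of free $\kk$-modules that is exact for $e\ge1$, and this exactness survives any tensor product. The lemma therefore holds at $V$ for $\cK(X\ast B)=X\ast\cK(B)$ whenever $X_0=0$. By Lemma \ref{lemma:hopf} it holds for $\ker(\Lambda\to B)$, and hence for $B$. Another application of Lemma \ref{lemma:hopf} gives the general case.
\end{proof}

\subsection{Two-sided Hopf modules}\label{section:twosided}

A {\em two-sided Hopf module} is a module $M$ with a bicomodule structure $M\to B\ast M\ast B$ that is a module map. Since $B$ is flat over $\kk$, these form an abelian category. For a system $X$ concentrated in one degree, set
\[\Omega(X)=B\ast X\ast B.\]
Applying a module map $f\colon M\to X$ to the middle factor of the coaction gives a morphism $\widehat f\colon M\to\Omega(X)$.

Let $\Cot^s(M)$ be the cohomology of the two-sided cobar complex, whose $s^{\text{th}}$ term is $\bigoplus_{i+j=s}B_+^{\ast i}\ast M\ast B_+^{\ast j}$. It has the usual formal properties:
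\begin{itemize}
\item $\Cot^0(M)$ consists of the $y$ with coaction $1\otimes y\otimes1$.
\item Short exact sequences give long exact sequences.
\item $\Cot^0(\Omega(X))=X$, and $\Cot^s(\Omega(X))=0$ for $s>0$.
\item $\Cot^s(B)$ is the cohomology of the cobar complex $\kk\to B_+\to B_+\ast B_+\to\cdots$.
\end{itemize}
Consequently $C_B=(B\ast B)/\Delta(B)$, which vanishes in degree $0$, satisfies
\begin{equation}\label{eqn:shift}
\Cot^s(C_B)\cong\Cot^{s+1}(B).
\end{equation}
For $s=0$, a primitive $z$ corresponds to the class of $z\otimes1$.

\subsubsection{The modules \texorpdfstring{$\Omega(X)$}{Omega(X)}}

Let $X$ be concentrated in degree $e$. For elements on complementary subspaces, define
\[(a'\otimes b')(a\otimes x\otimes b)=(-1)^{|b'|(|a|+e)}\,a'a\otimes x\otimes b'b.\]
This gives a graded-commutative product on $B\ast B$ and an action of $B\ast B$ on $\Omega(X)$. Set $\lambda_v=[v]\otimes1$ and $\mu_v=1\otimes[v]$, so that $v\cdot y=(\lambda_v+\mu_v)y$. Then $\Omega(X)(V)$ is spanned by the {\em monomials} $\epsilon_1\cdots\epsilon_mx$, where $V=Rv_1\oplus\cdots\oplus Rv_m\oplus W$, each $\epsilon_i$ is $\lambda_{v_i}$ or $\mu_{v_i}$, and $x\in X(W)$.

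A $\kk[O]$-module $E$ defines a system $E(V)=E\otimes_{\kk[O]}\kk[\Or(V)]$. For $e\ge1$, the systems $E_e$ are exactly the systems in degree $e$ on which $\SL^\pm$ acts trivially. There is a module map $\pi\colon\Omega(E_e)\to E_{e+1}$ given by $\pi(\lambda_vx)=v\wedge x=-\pi(\mu_vx)$. Set
\[d=\widehat\pi\colon\Omega(E_e)\to\Omega(E_{e+1})\qquad\text{and}\qquad Z(E_e)=\ker d.\]
Write $\kk$ also for the trivial $O$-module. Wedging with the orientations of the two outer factors gives an isomorphism
\begin{equation}\label{eqn:twist}
\Omega(E_e)(V)\cong E(V)\otimes\Omega(\kk_e)(V)
\end{equation}
that is compatible with $d$ and with the complexes \eqref{eqn:q}.

\begin{lemma}\label{lemma:omega}
Let $X$ be concentrated in degree $e$ and let $E$ be a $\kk[O]$-module.
\begin{enumerate}
\item $\Omega(X)$ is generated in degrees $\le e+1$.
\item If $e\ge1$ and $E_e$ is the system of $\SL^\pm$-coinvariants of $X$, then $\pi$ induces an isomorphism $Q_0(\Omega(X))_{e+1}\cong E_{e+1}$.
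\item If $e\ge1$, then $Z(E_e)=d(\Omega(E_{e-1}))$. In particular, $Z(E_e)$ is generated in degree $e$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), it is enough to show that $Q_0(B\ast B)_2=0$. In this group $\lambda_u\lambda_v$, $-\lambda_u\mu_v$, $-\mu_u\lambda_v$ and $\mu_u\mu_v$ have a common class $c(u,v)$. The second expression is unchanged by adding a multiple of $u$ to $v$, and the third by adding a multiple of $v$ to $u$. So $c$ is constant on $\SL_2(R)$-orbits of bases. If $B$ is a quotient of $A$, then \eqref{eqn:byk} gives $c=2c$. If $2$ is invertible, we use $c(u,v)=c(v,-u)=-c(u,v)$.

For (2), the group in question is spanned by classes $\lambda_vx\equiv-\mu_vx$ with $V=Rv\oplus W$ and $x\in X(W)$. The first expression is fixed by the shears $w\mapsto w+\phi(w)v$, the second by the shears $v\mapsto v+w$, and both by $v\mapsto-v$. These generate $\SL^\pm(V)$, which therefore acts trivially. It is also transitive on pairs $(v,W)$. So for one such pair, $x\mapsto\lambda_vx$ is onto and factors through $E(W)$. Its composition with $\pi$ is the isomorphism $E(W)\to E(V)$, and (2) follows.

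For (3), part (1) gives $d^2=0$ for degree reasons. Filter the complex $\Omega(\kk_\bullet)$ by the degree of the right-hand factor. The graded pieces are the complexes $\cK(B)\ast B_j$, so by Lemma \ref{lemma:koszul} it is exact for $e\ge1$. At each $V$ it is a bounded complex of free $\kk$-modules, so \eqref{eqn:twist} gives the result for all $E$.
\end{proof}

\subsubsection{The structure theorem}

We can now describe all two-sided Hopf modules that vanish in degree $0$. The answer resembles Rudakov's description of modules of tensor fields \cite{Rud}, with $Z(E_e)$ in the role of closed forms.

\begin{proposition}\label{proposition:structure}
Let $M$ be a two-sided Hopf module with $M_0=0$. It has a filtration $M=M^1\supset M^2\supset\cdots$, with $M^e$ zero below degree $e$, for which there are $\kk[O]$-modules $E^e$ and exact sequences
\begin{gather*}
0\to X^e\to\Cot^0(M)_e\to E^e_e\to0,\\
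0\to\Omega(X^e)\to M^e/M^{e+1}\to Z(E^e_e)\to0.
\end{gather*}
For $s\ge1$, we have $\Cot^s(M)\cong\bigoplus_{e\ge1}E^e_{e+s}$.
\end{proposition}
\begin{proof}
Given $M^e$, set $X=M^e_e$. Let $M^{e+1}$ and $L$ be the kernel and image of the morphism $M^e\to\Omega(X)$ induced by the projection to $X$. An element of $\Cot^0(M)_e$ is killed by each of the earlier morphisms, and an element of $M^e_e$ has trivial coaction. Hence $X=\Cot^0(M)_e$.

Since $L$ contains $X$, Lemma \ref{lemma:omega}(2) shows that $(\Omega(X)/L)_{e+1}=E_{e+1}$ for some quotient $E_e$ of $X$. Set $E^e=E$ and $X^e=\ker(X\to E_e)$. If $f\colon\Omega(X)\to E_{e+1}$ is the projection, then $\widehat f$ is the composition
\[\Omega(X)\longrightarrow\Omega(E_e)\xrightarrow{\ d\ }\Omega(E_{e+1}).\]
The subcomodule $L$ is killed by $f$, so $L\subset\ker\widehat f$, with equality in degrees $\le e+1$. But $\ker\widehat f$ is an extension of $Z(E_e)$ by $\Omega(X^e)$, so by Lemma \ref{lemma:omega} it is generated in degrees $\le e+1$. Thus $L=\ker\widehat f$, which gives the second exact sequence.

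By Lemma \ref{lemma:omega}(3), we now have a resolution
\[0\to L\to\Omega(X)\to\Omega(E_{e+1})\to\Omega(E_{e+2})\to\cdots.\]
Hence $\Cot^0(L)=X$ and $\Cot^s(L)=E_{e+s}$ for $s\ge1$. In the spectral sequence of the filtration, a differential goes from $\Cot^s$ of layer $e$ to $\Cot^{s+1}$ of a layer $e'>e$. These lie in the different degrees $e+s$ and $e'+s+1$, so all differentials vanish. The last assertion follows.
\end{proof}

We will apply this to $C_B$ and to the following quotients. For a surjection $B'\to B$ of symbol coalgebras, $B'$ is a $B$-bicomodule. Using its two coactions, define
\[\delta\colon B'\ast B'\to B'\ast B_+\ast B',\qquad\delta(a\otimes a')=\Delta a\otimes a'-a\otimes\Delta a'.\]
This is a morphism of two-sided Hopf modules over $B'$, and it factors through $C_{B'}$.

\begin{lemma}\label{lemma:delta}
If $\kk$ is a field, then $\Cot^0(\operatorname{im}\delta)=\Prim(B)$, and the map $\Cot^0(C_{B'})\to\Cot^0(\operatorname{im}\delta)$ is the natural map $\Prim(B')\to\Prim(B)$.
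\end{lemma}
\begin{proof}
An element of $\Cot^0(\operatorname{im}\delta)$ has the form $1\otimes z\otimes1$. The next cobar differential $B'\ast B\ast B'\to B'\ast B\ast B\ast B'$ kills it, so $z$ is primitive.

Conversely, a primitive $z$ is coinvariant in the right $B$-comodule $B/\kk$. By Lemma \ref{lemma:hopf}, the kernel of $B'/\kk\to B/\kk$ is an iterated extension of cofree comodules, so $z$ has a coinvariant lift $\widetilde z$. Its coaction in $B'\ast B$ is $\widetilde z\otimes1+1\otimes z$, so $\delta(\widetilde z\otimes1)=1\otimes z\otimes1$. This formula also proves the last assertion.
\end{proof}

\section{Restriction to parabolic subgroups}\label{section:restriction}

We relate $r_n$ to the cobar complex in \S\ref{section:translate} and bound the degrees of rational primitives in \S\ref{section:rational}. Theorems \ref{theorem:main} and \ref{theorem:four} follow in \S\ref{section:mainproof} and \S\ref{section:four}. Throughout, $\Gamma=\Gamma_n(N)$.

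\subsection{Restriction and the coproduct}\label{section:translate}

{\Byk}'s theorem \cite{Byk,CP} presents $\St_n(\Q)$ by the symbols of bases of $\Z^n$, subject to the relations that define $A$. So $\St_n(\Q)_\Gamma\otimes\kk$ is the component of $A(R^n)$ with the standard orientation. All the orientation components are isomorphic, since $\GL_n(R)$ permutes them transitively.

Let $P$ have blocks of sizes $n_1,\ldots,n_s$. By \cite{BS}, its closed Borel--Serre face is a contractible manifold of dimension $\nu+n-s$. The group $\Gamma_P$ acts on it freely and cocompactly, preserving orientation. Its homology relative to its boundary is $\bigotimes_i\St_{n_i}(\Q)$, in degree $n-s$. Since $\Gamma_P$ maps onto $\prod_i\Gamma_{n_i}(N)$, Poincar\'e--Lefschetz duality gives
\[\HH^\nu(\Gamma_P;\kk)\cong\bigotimes_i\St_{n_i}(\Q)_{\Gamma_{n_i}(N)}\otimes\kk.\]
Duality turns restriction to a codimension-one face into the boundary map. On the building, this takes a top cycle to its part in the link of a vertex $W$, which on apartments is the $W$-component of $\Delta$. Finally, the $\Gamma$-conjugacy classes of parabolic subgroups correspond to flags in $R^n$ with an orientation on each graded piece, the product of the orientations being standard.

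It follows that the standard component of the cobar complex of $A$ at $R^n$ is
\[\HH^\nu(\Gamma;\kk)\to\bigoplus_{\text{two blocks}}\HH^\nu(\Gamma_P;\kk)\to\bigoplus_{\text{three blocks}}\HH^\nu(\Gamma_P;\kk)\to\cdots,\]
with sums over conjugacy classes and with alternating sums of restrictions as maps. Over $\Z$, the quotient $\oA$ of $A$ by its torsion is a symbol coalgebra. We have shown the following.

\begin{lemma}\label{lemma:translate}
The kernel and cokernel of $\overline r_n$ are the standard components of $\Prim(\oA)(R^n)$ and $\Cot^2(\oA)(R^n)$. The same holds for restriction with coefficients in a field $\kk$, with $A\otimes\kk$ in place of $\oA$.
\end{lemma}

\subsection{Rational primitives}\label{section:rational}

This is the only place where we use automorphic forms.

\begin{proposition}\label{proposition:rational}
For $\kk=\Q$, the coalgebra $A$ has no nonzero primitives of degree $n\ge4$.
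\end{proposition}
\begin{proof}
We divide the proof into three steps.

\begin{step}\label{step:lift}
Every primitive of $A$ of degree $n$ lifts to a primitive of $\Lambda$.
\end{step}

Over $\Q$, the module $\Lambda$ is a symbol coalgebra. Apply Lemma \ref{lemma:delta} to $\Lambda\to A$, and let $M$ be the kernel of $C_\Lambda\to\operatorname{im}\delta$. The cokernel of $\Prim(\Lambda)\to\Prim(A)$ embeds in $\Cot^1(M)$. By Proposition \ref{proposition:structure}, the finite group $\SL(V)$ acts trivially on it. By \eqref{eqn:coinv}, the rational representation $A(V)$ has no trivial subquotient, so this cokernel is zero.

\begin{step}\label{step:interior}
Every primitive in the standard component lies in the image of
\begin{equation}\label{eqn:interior}
\HH_{n-1}(Y;\Q)\longrightarrow\HH_{n-1}(Y,\partial Y;\Q)=\St_n(\Q)_\Gamma\otimes\Q,
\end{equation}
where $Y$ is the Borel--Serre compactification of the locally symmetric space of $\Gamma$.
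\end{step}

Let $G=\GL_n(\Z)$. The faces $F$ of the $(n-1)$-dimensional permutohedron $\Pi$ are indexed by the ordered partitions $(S_1,\ldots,S_s)$ of $\{1,\ldots,n\}$. Such a partition gives a coordinate flag that begins with $\langle e_i:i\in S_1\rangle$. Let $U_F\subset G$ be the unipotent radical of its stabilizer. Form a $G$-complex $D$ from $G\times\Pi$ by identifying $(g,x)$ with $(gu,x)$ for $x\in F$ and $u\in U_F$.

The top cells of $\Gamma\backslash D$ are the ordered bases of $R^n$ with the standard orientation. A codimension-one cell over a given facet is an ordered basis of a subspace together with an ordered basis of the quotient. Send each symbol to the signed sum of its $2^nn!$ ordered bases. The cellular boundary then corresponds to the reduced coproduct, so primitives of $\Lambda$ go to cycles.

Let $C\cT$ be the poset of nonzero subspaces of $\Q^n$, which is a cone on $\cT_n(\Q)$. Sending the barycenter of $g\times F$ to $\langle ge_i:i\in S_1\rangle$ defines an equivariant map $D\to C\cT$. It takes each top cell with degree $\pm1$ to the cone on its apartment. In equivariant homology, \eqref{eqn:interior} is the map $\HH^\Gamma_{n-1}(C\cT)\to\HH^\Gamma_{n-1}(C\cT,\cT_n(\Q))$. By Step \ref{step:lift}, it is therefore enough to show that $\HH_*^\Gamma(D;\Q)\to\HH_*(\Gamma\backslash D;\Q)$ is onto.

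Let $\cF$ be a free resolution of $\Q$ over $\Q[G]$. On chains, this map is the total complex over the faces $F$ of
\[(\cF\otimes\Q[\Gamma\backslash G])_{U_F}\longrightarrow\cF_{U_F}\otimes\Q[\Gamma\backslash G/U_F]\longrightarrow\Q[\Gamma\backslash G/U_F].\]
The first arrow is a quasi-isomorphism, because a finitely generated nilpotent group has the same rational homology as its finite-index subgroups. The second has a section that is natural in $F$, given by a fixed element of $\cF_0$ of augmentation $1$. This proves the step.

\begin{step}
The map \eqref{eqn:interior} is zero for $n\ge4$.
\end{step}

Its image is dual to the interior cohomology of $Y$ in degree $n-1$. By \eqref{eqn:coinv}, no nonzero interior class in this degree is $\SL_n(\Z)$-invariant. Every complex interior class is represented by a square-integrable harmonic form $\eta$, and such forms come from the cohomological representations in the discrete spectrum \cite{BG}. We use two classifications.
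\begin{itemize}
\item An irreducible constituent of the discrete spectrum of $\GL_n$ is the Langlands quotient of $\tau|\det|^{(b-1)/2}\times\cdots\times\tau|\det|^{(1-b)/2}$, where $n=ab$ and $\tau$ is cuspidal on $\GL_a$ \cite{MW}.
\item An irreducible unitary representation of $\GL_n(\R)$ that has cohomology with trivial coefficients is induced from a character of $\GL_{m_0}(\R)$ and Speh representations of groups $\GL_{2m_i}(\R)$, where $m_0\ge0$. Its cohomology begins in degree $q=\frac12\left(\binom{n+1}2-\binom{m_0+1}2-\sum_{i\ge1}m_i^2\right)$ \cite{Speh,VZ}.
\end{itemize}
Since $\tau_\infty$ is unitary and generic, its exponents lie in $(-\frac12,\frac12)$. Comparing Langlands data shows that every nonzero $m_i$ equals $b$. Thus $q=n(n+1-b)/4$ for $a$ even, and $q=(n+1)(n-b)/4$ for $a$ odd. For $a\ge2$ and $n\ge4$, this exceeds $n-1$ unless $a=b=2$. The case $a=1$ gives invariant forms. This settles $n\ge5$.

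For $n=4$, we use constant terms in the lowest degree, as Rohlfs--Speh do in \cite{RS}. There are no invariant $3$-forms, so only $a=b=2$ occurs. The infinitesimal character forces $\tau_\infty$ to be the discrete series of weight $3$. Suppose that $\eta\ne0$. Then its constant term $\eta_P$ is nonzero for some $P$ of type $(2,2)$. This is a $(\mathfrak{sl}_4,\SO(4))$-cocycle with values in a representation $I$ induced from cusp forms of weight $(3,3)$, and it represents the restriction of $[\eta]$ to $\Gamma_P$.

The $\SO(2)^2$-weights $(k_1,k_2)$ of the inducing representation satisfy $|k_1|+|k_2|\ge6$, while those of $\mathfrak{sl}_4/\mathfrak{so}_4$ satisfy $|k_1|+|k_2|\le2$. By Frobenius reciprocity, $I$ has no cochains in degrees $\le2$. So $\eta_P$ is not a coboundary in $I$. By \cite[Theorem III.3.3]{BW}, the cohomology of $I$ is a summand of the cuspidal cohomology of the face of $P$, tensored with an exterior algebra on one class of degree $1$. As it vanishes in degree $2$, its part in degree $3$ lies in the cuspidal cohomology of the face, which injects into $\HH^3(\Gamma_P;\C)$; see \cite[\S2]{Sch}. Thus $[\eta]$ is not interior, a contradiction.
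\end{proof}

\subsection{The proof of Theorem \ref{theorem:main}}\label{section:mainproof}

\begin{proof}[Proof of Theorem \ref{theorem:main}]
Take $\kk=\Z$ and $B=\oA$. By Proposition \ref{proposition:rational}, we have $\Prim(B)_n=0$ for $n\ge4$. This is injectivity, by Lemma \ref{lemma:translate}. Now apply Proposition \ref{proposition:structure} to $C_B$. By \eqref{eqn:shift}, each $E^e_e$ is a quotient of $\Prim(B)_e$, and
\begin{equation}\label{eqn:cobar}
\Cot^{s+1}(B)_n\cong E^{n-s}_n\qquad(1\le s<n).
\end{equation}
In particular, the cokernel of $\overline r_n$ is a component of $E^{n-1}_n$. We have $E^e=0$ for $e\ge4$. The groups $E^2$ and $E^3$ are finite by \eqref{eqn:coinv}. The theorem follows.
\end{proof}

In degree $2$, each component of the cobar complex is the boundary map from $\HH_1(\cX(N),\text{cusps})$ to $\HH_0(\text{cusps})$. Each component of $\Prim(B)_2$ is thus $\HH_1(\cX(N))$, and $E^1$ is free abelian of rank $h=|O|$.

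\begin{remark}
Let $b_n$ be the rank of $\HH^\nu(\Gamma_n(N))$ and let $f_n$ be the number of complete flags in $R^n$. Let $c_n$ be the rank of $\ker r_n$ for $n=2,3$, and set $c_n=0$ otherwise. Taking Euler characteristics of the cobar complex and using \eqref{eqn:cobar} gives
\[\Big(1+h\sum_{n\ge1}b_n\frac{x^n}{f_n}\Big)^{-1}=1+h\sum_{n\ge1}\big((-1)^n-c_n\big)\frac{x^n}{f_n}.\]
\end{remark}

\subsection{The obstruction in rank four}\label{section:four}

The proof of Theorem \ref{theorem:four} needs the following lemma, which we use again in \S\ref{section:kernel}.

\begin{lemma}\label{lemma:curve}
For an odd prime $p$, we have $\HH_1(\cX(p))_{\SL_2(\F_p)}=0$.
\end{lemma}
\begin{proof}
For $p\le5$ the curve is a sphere. For $p\ge7$, let $G$ be the quotient of $\SL_2(\Z)$ by the normal closure of the $p^{\text{th}}$ power of an elementary matrix. It is an extension of $\SL_2(\F_p)$ by $\pi_1(\cX(p))$, and $\HH_1(G)=\Z/\gcd(12,p)=0$. Since $\HH_2(\SL_2(\F_p))=0$, the five-term exact sequence gives the lemma.
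\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:four}]
Let $G_m=\SL_m^\pm(\F_p)$. Let $D_3\to D_2\to D_1\to D_0$ be the standard component of the integral cobar complex of $A$ at $\F_p^4$, so $\HH_2(D)=\operatorname{coker}r_4$. This is finite by Theorem \ref{theorem:main}. The groups $D_1$ and $D_0$ are free, so $\HH_1(D)$ and $\HH_0(D)$ can be computed using $\oA$. By \eqref{eqn:cobar} and Lemma \ref{lemma:curve}, we have $\HH_1(D)=0$ and $\HH_0(D)=\Z$ with trivial action. Hence $\HH_j(D\otimes\F_\ell)=\HH_j(D)\otimes\F_\ell$ for $j\le2$.

Suppose that $\HH_2(D)\otimes\F_\ell=0$. Then the hyperhomology $\HH_3(G_4;D\otimes\F_\ell)$ surjects onto $\HH_3(G_4;\F_\ell)$. The latter is nonzero: since $\ell$ divides $p^2-1$, Quillen's calculation \cite{Qui} shows that $\SL_2(\F_p)\to\GL_4(\F_p)$ is nonzero on $\HH_3(-;\F_\ell)$.

We obtain a contradiction by showing that $\HH_i(G_4;D_{3-i}\otimes\F_\ell)=0$ for $0\le i\le3$. Set $S_m=\St_m(\Q)_{\Gamma_m(p)}\otimes\F_\ell$. As $\ell\ne p$, Shapiro's lemma identifies this group with the sum, over compositions $4=m_0+\cdots+m_i$, of the degree-$i$ part of $\bigotimes_j\HH_*(G_{m_j};S_{m_j})$. Each summand vanishes by the following facts.
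\begin{itemize}
\item $\HH_j(G_1;S_1)=0$ for $j>0$, and $\HH_0(G_m;S_m)=0$ for $m\ge2$.
\item $\HH_1(G_3;S_3)=0$. Indeed, it is a quotient of $\HH_1(\SL_3(\Z);\St_3(\Q)\otimes\F_\ell)\cong\HH^2(\SL_3(\Z);\F_\ell)$, which vanishes for $\ell\ge5$ \cite{Sou}.
\item $\HH_j(G_2;S_2)=0$ for $j\le2$. To see this, use the exact sequence
\[0\to\HH_2(\cX(p);\F_\ell)\to C_2\to C_1\to S_2\to0\]
given by the chains on the Farey triangulation. The $C_i$ are induced from nontrivial characters of subgroups of order prime to $\ell$, so they have no homology. The first term has no coinvariants, since $G_2$ contains a reflection.
\end{itemize}
This proves the first assertion. If $\HH^3(\Gamma_3(p))$ has no $\ell$-torsion, then neither does $D_2$, so the cokernels of $r_4$ and $\overline r_4$ have the same $\ell$-part.
\end{proof}

\section{Generation results at prime level}\label{section:prime}

From now on, $N=p$ is an odd prime. We find generators for the cycles of $\partial$ in \S\ref{section:cycles}. We use them to prove Theorem \ref{theorem:torsion} in \S\ref{section:torsion} and Theorem \ref{theorem:kernel} in \S\ref{section:kernel}.

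\subsection{Generators for the cycles}\label{section:cycles}

Call $z$ a {\em cycle} if $\partial z=0$. A {\em suspension} is an element $([v]-[v'])c$, where $c$ is a cycle on a hyperplane $H$, the vector $v$ is not in $H$, and $v'-v\in H$.

\begin{lemma}\label{lemma:cycles}
Let $B$ be a symbol coalgebra that is a quotient of $A$, and let $M$ be a quotient of $A$ as a right Hopf module over $B$. Then every cycle in $M$ of degree $n\ge2$ is a sum of suspensions.
\end{lemma}
\begin{proof}
By Lemma \ref{lemma:koszul} applied to $\ker(\Lambda\to M)$, every cycle lifts to a cycle in $\Lambda$. The lemma on absolute generators in \cite[\S2.3.2]{MPP} says that the cycles in $\Lambda(V)$ are spanned by products $f_1\cdots f_k$, where $V=V_1\oplus\cdots\oplus V_k$ and each $f_i$ has one of two forms:
\begin{itemize}
\item $[v_0,v_1]+[v_1,v_2]+[v_2,v_0]$, for pairwise independent vectors in a plane $V_i$;
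\item $[v]-[bv+w]$, where $v$ spans $V_i$, the scalar $b$ is nonzero, and $w\in V_1\oplus\cdots\oplus V_{i-1}$.
\end{itemize}
Replacing $v_1$ by $bv_1$ changes the first form by $([v_1]-[bv_1])([v_2]-[v_0])$. After rescaling $v_1$ and $v_2$, it becomes a relation \eqref{eqn:byk}. So in $M$ we need only the second form. Splitting off the last factor, we see that modulo suspensions the cycles are spanned by elements $c\,([v]-[bv])$, with $c$ a cycle on a hyperplane. For $n\ge3$, we may assume by induction that $c$ is a suspension, and then so is this product.

For $n=2$, let $a$ generate $\F_p^\times$ and set $\xi(v)=[v]-[av]$. By telescoping, it is enough to treat $\xi(u)\xi(v)$. Adding a multiple of one of $u,v$ to the other changes this by two suspensions. Its class $c$ modulo suspensions is thus constant on the $\SL_2$-orbit of $(u,v)$, and the basis $(v,-u)$ gives $2c=0$. Now take $u_1=u$, $u_2=v$ and $u_3=-u-v$, with indices modulo $3$. Relation \eqref{eqn:byk} gives $\sum[u_i,u_{i+1}]=\sum[au_i,au_{i+1}]=0$, so
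\[\sum_i\xi(u_i)\xi(u_{i+1})=\sum_i\xi(u_i)\big([u_{i+1}]-[-u_{i-1}]\big).\]
The right side is a sum of suspensions. Hence $3c=0$, and so $c=0$.
\end{proof}

\subsection{Torsion}\label{section:torsion}

Theorem \ref{theorem:torsion} will follow from the next proposition.

\begin{proposition}\label{proposition:finite}
Let $\kk$ be a field and let $B=A/J$ be a symbol coalgebra with no primitives above degree $k\ge1$. Then the module $J$ is generated in degrees $\le k+4$.
\end{proposition}

In its proof, $\Omega$ and $Z$ are formed over $A$. We need the following lemma.

\begin{lemma}\label{lemma:relations}
Let $\kk$ be a field. If $X$ is concentrated in degree $e\ge0$, then $Q_1(\Omega(X))$ vanishes above degree $e+4$. For $e\ge1$, so does $Q_1(Z(E_e))$.
\end{lemma}
\begin{proof}
Let $M=\Omega(X)$ and let $V$ have rank $e+m$ with $m\ge5$. Let $\widetilde M$ be the cokernel of the first map in \eqref{eqn:q}. We must construct a linear map $s\colon M(V)\to\widetilde M$ with $s(v\cdot y)=v|y$.

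By Lemma \ref{lemma:omega}(1), an element $\alpha\in A\ast A$ of degree $2$ can be written as $\sum_i u_i\cdot\alpha_i$. Choose such an expression. For $y\in M$ on a complementary subspace, set $s(\alpha;y)=\sum_i u_i|\alpha_iy$. The relations in $\widetilde M$ give
\begin{equation}\label{eqn:exchange}
s(\alpha;v\cdot y')=v|\alpha y',\qquad\text{and hence}\qquad s(\alpha;\beta y'')=s(\beta;\alpha y'')
\end{equation}
for $\beta\in A\ast A$ of degree $2$. Both identities hold for any chosen expressions.

Given a monomial $\epsilon_1\cdots\epsilon_mx$, move any two of the $\epsilon_i$ to the front, with the appropriate sign, and use their product as $\alpha$. This gives an element of $\widetilde M$. By \eqref{eqn:exchange}, disjoint pairs give the same element. Since $m\ge5$, any two pairs are joined by a chain of successively disjoint pairs. So the element depends on no choices, and we take it as the value of $s$.

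This value is linear in $x$, antisymmetric in the $\epsilon_i$, and independent of the signs of the $v_i$. The remaining relations among monomials in $M(V)$ are generated by:
\begin{itemize}
\item relation \eqref{eqn:byk} between two $\lambda$'s or two $\mu$'s;
\item adding to the vector of a $\mu$ either an element of $W$ or a multiple of the vector of a $\lambda$;
\item shearing $W$, together with $x$, along the vector of a $\lambda$.
\end{itemize}
Each involves at most two of the $\epsilon_i$. Computing $s$ with a pair that is not involved shows that $s$ respects it. So $s$ is well defined, and \eqref{eqn:exchange} gives $s(v\cdot y)=v|y$.

For the second assertion, \eqref{eqn:twist} reduces us to $E=\kk$. In view of the exact sequence
\[0\to Z(\kk_{e-1})\to\Omega(\kk_{e-1})\to Z(\kk_e)\to0,\]
it is enough to show that $Z(\kk_{e-1})$ is generated in degrees $\le e$. For $e\ge2$, this follows from Lemma \ref{lemma:omega}(3). By Lemma \ref{lemma:hopf}, the module $Z(\kk_0)\subset A\ast A$ is generated by its right coinvariant elements, which are the $z\otimes1$ with $z$ a cycle. For a suspension, we have
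\[([v]-[v'])c\otimes1=v\cdot(c\otimes1)-v'\cdot(c\otimes1).\]
Lemma \ref{lemma:cycles} now shows that $Z(\kk_0)$ is generated in degrees $\le1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{proposition:finite}]
Form $\delta$ for the map $A\to B$. By Lemma \ref{lemma:delta}, the filtration of $\operatorname{im}\delta$ in Proposition \ref{proposition:structure} has no layers with $e>k$. By Lemma \ref{lemma:relations}, the system $Q_1(\operatorname{im}\delta)$ vanishes above degree $k+4$. As $A\ast A$ is generated in degrees $\le1$, the module $\ker\delta$ is generated in degrees $\le k+4$.

Let $\varepsilon$ be the counit, and consider the module map $1\ast\varepsilon-\varepsilon\ast1\colon\ker\delta\to A$. Applying $\varepsilon$ to the outer factors of $\delta$ shows that it lands in $J$. If $z\in J$ is coinvariant for the right $B$-coaction, then $z\otimes1$ lies in $\ker\delta$ and maps to $z$. These $z$ generate $J$ by Lemma \ref{lemma:hopf}. So $J$ is a quotient of $\ker\delta$.
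\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:torsion}]
Work over $\Z$, and let $J$ be the torsion submodule of $A$. In degrees $\ge5$, Theorem \ref{theorem:main} identifies $\oA$ with the kernel of the map $\oA_+^{\,\ast2}\to\oA_+^{\,\ast3}$ of free abelian groups. This kernel is a direct summand. So for every prime $\ell$, the coalgebra $\oA\otimes\F_\ell$ has no primitives above degree $4$.

Since $\oA$ is free, $J\otimes\F_\ell$ is the kernel of $A\otimes\F_\ell\to\oA\otimes\F_\ell$. Proposition \ref{proposition:finite} shows that $Q_0(J)\otimes\F_\ell$ vanishes above degree $8$. Each $J(V)$ is finite, so $Q_0(J)$ vanishes there too. This proves (1).

For $V=\F_pv\oplus H$, the map $A(H)\to A(V)$ given by $v$ is injective, since the $H$-component of $\Delta(v\cdot y)$ is $\pm y\otimes[v]$. So the exponent in each rank divides the exponent in the next rank. By (1), these exponents all divide the one in rank $8$. Hence $e(p)$ kills the torsion of $A$ and of $A\ast A$, and (2) follows from Theorem \ref{theorem:main}.

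For (3), work over $\F_\ell$. Divide $A$ by the submodule generated by its primitives of degree $9$, divide the result by the submodule generated by its primitives of degree $10$, and so on. By hypothesis, we obtain a symbol coalgebra $A/J'$ with no primitives above degree $4$. The module $J'$ vanishes in degrees $\le8$, so $J'=0$ by Proposition \ref{proposition:finite}. Thus $\Prim(A)_n=0$ for $n\ge5$. By Proposition \ref{proposition:structure} and \eqref{eqn:shift}, we have $\Cot^2(A)_n=0$ for $n\ge6$. Now apply Lemma \ref{lemma:translate}.
\end{proof}

\subsection{The kernel of the Lee--Szczarba map}\label{section:kernel}

Work over $\Z$. Let $T_n$ be the image of the iterated coproduct $A_n\to A_1^{\ast n}$. On the standard component, this map is \eqref{eqn:ls} followed by the inclusion of top cycles into top chains. The $T_n$ form a symbol coalgebra $T$. Let $T'$ be the quotient of $A$ by the submodule generated by $\Prim(A)_2$. It is a right Hopf module over $T$, and Theorem \ref{theorem:kernel} says that $T'\to T$ is injective.

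We start with some formulas. For a symbol $\sigma=[v_1,\ldots,v_j]$, write $s=v_1+\cdots+v_j$. Relation \eqref{eqn:byk} and induction give $\sigma=(\partial\sigma)[s]$ in $A$. Since $\partial(\sigma\tau)=\sigma\,\partial\tau+(-1)^{|\tau|}(\partial\sigma)\tau$, we deduce that
\begin{equation}\label{eqn:local}
\partial(\sigma\tau)=(\partial\sigma)\,\partial([s]\tau).
\end{equation}
For $a\in\F_p^\times$, let $t=t_a$ be the automorphism of $A_1^{\ast n}$ that multiplies the vector in the last factor by $a$. Then
\begin{equation}\label{eqn:t}
t(\sigma)=(\partial\sigma)[as]\qquad\text{and}\qquad t\big(y\,([v]-[v'])\big)=t(y)\,([v]-[v'])
\end{equation}
for $y\in T(H)$ of positive degree and $v'-v\in H$. For the first formula, the terms of the coproduct of $(\partial\sigma)[as]$ whose last factor is some $[v_i]$ cancel in pairs, so we can compare with the case $a=1$. For the second, the terms ending in $[v]$ cancel those ending in $[v']$. In particular, $t$ preserves $T$.

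\begin{proof}[Proof of Theorem \ref{theorem:kernel}]
We have $T'=T$ in degrees $\le2$. Let $V$ have rank $n\ge3$, and assume that $T'=T$ in smaller degrees. We will lift $t$ to $T'(V)$. For an ordered basis $\sigma$ of $V$ with sum $s$, define
\[\rho(\sigma)=\rho_a(\sigma)=(\partial\sigma)[as]\in T'(V).\]
This is the subdivision that defines the retraction in \cite[Lemma 2.46]{MPP}. It is antisymmetric. If now $\sigma$ is an initial segment of the basis, of degree at least $2$ and with sum $s$, then \eqref{eqn:local} gives
\begin{equation}\label{eqn:rho}
\rho(\sigma\tau)=(\partial\sigma)\,t([s]\tau).
\end{equation}
So $\rho$ does not depend on the sign of the last vector, and it defines a map $\Lambda(V)\to T'(V)$.

\begin{claim}\label{claim:suspend}
If $V=H\oplus\F_pv$, $y\in\Lambda(H)$ and $v'-v\in H$, then $\rho\big(y\,([v]-[v'])\big)=t(y)\,([v]-[v'])$.
\end{claim}
\begin{proof}[Proof of claim]
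For independent vectors $s$ and $v$, define
\[\theta(s,v)=t[s,v]-[as,v]=[s]\otimes[av]-[as]\otimes[v]\in T_2.\]
For fixed $s$, this depends only on $\pm v$ modulo $s$. If $\sigma$ is a basis of $H$ with sum $s$, then \eqref{eqn:t} and \eqref{eqn:rho} give
\begin{equation}\label{eqn:theta}
\rho(\sigma[v])-t(\sigma)[v]=(\partial\sigma)\,\theta(s,v).
\end{equation}
So the left side is unchanged by adding multiples of $s$ to $v$. It also does not depend on the signs of the entries of $\sigma$. As these signs vary, the sums $s$ span $H$, because $p$ is odd. Both sides of \eqref{eqn:theta} therefore depend only on $v$ modulo $H$, which proves the claim.
\end{proof}

\begin{claim}
The map $\rho$ factors through $T'(V)$.
\end{claim}
\begin{proof}[Proof of claim]
The kernel of $\Lambda\to T'$ is generated by the $1$-cycles $\gamma$ in the Farey graphs of the copies of $\cX(p)$, one copy for each oriented plane. For $n\ge4$, we have $\rho(\sigma\gamma)=0$ by \eqref{eqn:rho}.

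Let $n=3$. Write $V=H\oplus\F_pv$, fix an orientation $\omega$ of $H$, and set $\zeta(\gamma)=\rho(\gamma[v])$. For $\sigma=[v_1,v_2]$, formula \eqref{eqn:rho} and Claim \ref{claim:suspend} give $\rho(\sigma[v])=\rho((\partial\sigma)[s,v])$. So $\zeta$ kills boundaries of triangles and is defined on $\HH_1(\cX(p))$. It is $\SL(H)$-equivariant. By Lemma \ref{lemma:curve}, it is enough to show that $\SL(V)$ fixes each $\zeta(\gamma)$.

Since $t(\gamma)=0$, Claim \ref{claim:suspend} shows that $\zeta(\gamma)$ is fixed by the shears $v\mapsto v+w$ with $w\in H$. It remains to treat a shear $g$ that fixes $v$ and sends $w\in H$ to $w+\phi(w)v$. As $\gamma=0$ in $T'$, the element $\zeta(\gamma)$ is the sum over the edges $[v_1,v_2]$ of $\gamma$ of
\[\rho[v_1,v_2,v]-[v_1,v_2,av]=-([v_1]-[v_2])\,\theta(v,m),\qquad m=v_1+v_2.\]
The factor $\theta(v,m)$ is fixed by $g$. So $g-1$ takes this term to $F(v_1)-F(v_2)$, where
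\[F(u)=([u]-[gu])\,\theta(v,m).\]
Apply the conclusion about \eqref{eqn:theta} to $\sigma=[u+v,-u]$. It shows that $([u+v]-[u])\,\theta(v,m)$ depends on $m$ only up to sign and modulo $\langle u,v\rangle$. By telescoping, so does $F(u)$. This class of $m$ is determined by the condition that $u\wedge m$ represents $\omega$. Hence $F(u)$ depends only on the vertex $\pm u$, and not on the edge. Since $\gamma$ is a $1$-cycle, the terms $F(v_1)-F(v_2)$ sum to zero.
\end{proof}

To finish, let $z\in T'(V)$ have orientation $\omega$ and map to zero in $T(V)$. Define $\rho_\omega\colon T'(V)\to T'(V)$ to be $\rho_a$ on the component of orientation $a^{-1}\omega$. Since $\rho_1$ is the identity, $\rho_\omega(z)=z$.

As $T'=T$ in degree $n-1$, the element $z$ is a cycle. Applying Lemma \ref{lemma:cycles} repeatedly, we write it as a sum of elements $([u]-[bu])\,y$. Here $y=\prod_{i=2}^n([v_i]-[v_i'])$, and each $v_i'-v_i$ lies in the span of $u,v_2,\ldots,v_{i-1}$. Each of $[u]y$ and $[bu]y$ has a single orientation. By Claim \ref{claim:suspend} and \eqref{eqn:t}, the map $\rho_\omega$ sends both to $[cu]y$, where $c$ is chosen so that this has orientation $\omega$. Hence $z=\rho_\omega(z)=0$.
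\end{proof}

\end{document}
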